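\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BR}{{\mathbb R}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\esssup}{\mathop{\mathrm{ess\,sup}}}

\begin{document}
\title{Multi-player Dynkin Games on Filtered Probability Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the existence of $\varepsilon$-equilibria in nonzero-sum Dynkin
games in discrete time with infinite horizon, randomized stopping and
arbitrary adapted payoffs with integrable supremum. For three players the
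result holds on every filtered probability space. For any number of players
it holds whenever $\FF_\infty$ is atomless conditionally on each $\FF_n$. In
particular, every such game has an $\varepsilon$-equilibrium if the players
observe the tosses of a public coin. For a general filtration we reduce the
problem to deterministic games. The equilibria are obtained by penalization
from a system of reflected backward equations.
\end{abstract}

\footnotetext{{\em MSC2020 subject classifications.} Primary 60G40, 91A55;
Secondary 91A15, 60H10.}

\section{Introduction}

This paper is concerned with approximate Nash equilibria in Dynkin games with
more than two players. For two players they are known to exist under an
integrability assumption alone. For three or more players the question has,
to our knowledge, remained open, and the available results restrict the
payoffs or the order of moves, or require a mediator. We answer it
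affirmatively for three players on an arbitrary filtered probability space,
and for any number of players on every space whose randomness is never
exhausted.

Zero-sum stopping games go back to Dynkin \cite{Dynkin} and Neveu
\cite{Neveu}. Rosenberg, Solan and Vieille \cite{RSV} proved that they have a
value in randomized strategies without any order between the payoffs.
Shmaya and Solan \cite{ShS} obtained $\varepsilon$-equilibria in all
two-player nonzero-sum games, after the deterministic case had been treated
in \cite{SSV}. For more players equilibria are known under order conditions on
the payoffs \cite{HH} and when only one player may stop at each date
\cite{MY}. Heller \cite{Heller} constructed correlated
$\varepsilon$-equilibria, in which a mediator sends private signals. More is
known about quitting games, that is, games whose payoffs depend neither on
time nor on chance. They have $\varepsilon$-equilibria if there are three
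players (Solan \cite{Solan}), and for any number of players if a public
randomization device is added (Solan and Solan \cite{SoSo}). Further
sufficient conditions are given in \cite{AKRS,Simon,SV}.

Let $(\Omega,\FF,(\FF_n)_{n\ge0},P)$ be a filtered probability space,
$\FF_\infty=\bigvee_n\FF_n$, and let $I=\{1,\dots,d\}$ be the set of players.
The data of the game are an $\FF_\infty$ measurable random vector
$\xi\in\BR^d$ and, for each nonempty $S\subset I$, an adapted $\BR^d$-valued
process $R(S)$. A strategy of player $i$ is an adapted process $x^i$ with
values in $[0,1]$. If the game is still running at date $n$, the players stop
independently with probabilities $x^1_n,\dots,x^d_n$. Let $\theta$ be the
first date at which somebody stops and $S$ the set of those who stop then.
The vector of expected payoffs is
\[
J(x)=E\big(R_\theta(S)\mathbf 1_{\{\theta<\infty\}}
+\xi\mathbf 1_{\{\theta=\infty\}}\big).
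\]
A profile $x=(x^1,\dots,x^d)$ is an $\varepsilon$-equilibrium if
$J^i(u,x^{-i})\le J^i(x)+\varepsilon$ for every $i$ and every strategy $u$ of
player $i$. Our only assumption on the data is
\begin{enumerate}
\item[(H1)] $E\big(|\xi|+\sup_{n,S}|R_n(S)|\big)<\infty$.
\end{enumerate}

In Section \ref{sec3} we prove that an $\varepsilon$-equilibrium exists for
every $d$ and every $\varepsilon>0$ if the filtration satisfies
\begin{enumerate}
\item[(H2)] for every $m$ there is an $\FF_\infty$ measurable real random
variable whose conditional law given $\FF_m$ has a.s.\ no atoms.
\end{enumerate}
This holds, for example, for Brownian motion observed at integer dates and
for the filtration of any nondegenerate random walk. It also holds after a
sequence of public coin tosses is added to an arbitrary filtration, so the
theorem of \cite{SoSo} extends from quitting games to all Dynkin games. In
Section \ref{sec4} we drop (H2) and show that, for each $d$, the existence
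problem is equivalent to its deterministic special case. In Section
\ref{sec5} we solve the deterministic case for $d\le3$. It follows that every
three-player game satisfying (H1) has an $\varepsilon$-equilibrium, which
contains the main theorem of \cite{ShS}.

Our construction has a parallel in the treatment of reflected backward equations by
Klimsiak \cite{Kl}. There the filtration has no special structure, the
martingale part of the solution is left unspecified, and the reflection at a
barrier $L$ is obtained in two pieces. Between its predictable jumps it is the
limit of the penalization term $n(Y-L)^-$, and the jumps are given by the
one-step rule $Y_{t-}=L_{t-}\vee{}^pY_t$. With two barriers the solution is
the value of a zero-sum Dynkin game. Our steps are also of two kinds.
In a penalization step, a player whose continuation value is at or below her
barrier stops with a small probability. In a jump step we iterate a
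one-step rule, given by a Nash equilibrium of a one-shot game. The
comparison principle that controls the approximations in \cite{Kl} fails for
systems. Indeed, penalizing one coordinate may push another one below its
barrier, and the jump that corrects this may land so far above all the
barriers that nobody wants to stop any more. We overcome this by using the
freedom in the martingale part. The jump is carried out only on an event
whose conditional probability is chosen so that the value stays next to the
barriers. Penalization can then be repeated until the game ends with
probability close to one.

Several ingredients come from the literature on quitting games. Building
equilibria from backward orbits with a large total stopping probability is an
idea of \cite{SV}, developed in \cite{Simon}. Keeping the continuation values
on the boundary of an orthant with the help of public lotteries is an idea of
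\cite{SoSo}, where it is implemented by linear complementarity problems. In
Section \ref{sec5} we use the cyclic equilibria of \cite{FTV,Solan}, a
perturbation of the continuation payoff in the spirit of \cite{Solan,SoSo},
and Ramsey's theorem as in \cite{SSV}.

We do not settle the case of deterministic games with $d\ge4$ and no public
signal, which includes quitting games. By Theorem \ref{th4.1} it is the only
case left. Discreteness of time is essential, since in continuous time a
three-player game may have no $\varepsilon$-equilibrium even for constant
payoffs \cite{LSV}.

\section{Dynkin games and reflected systems}
\label{sec2}

Inequalities between vectors and the operations $\vee$, $(\cdot)^+$ are
understood coordinatewise, and $|\cdot|$ is the maximum norm. A scalar added
to a vector is added to each coordinate. Intervals of dates consist of
integers, and $R_n(i)$ stands for $R_n(\{i\})$.

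If the data $(R,\xi)$ are replaced by $(\tilde R,\tilde\xi)$, then $J(x)$
changes by at most $E(|\xi-\tilde\xi|+\sup_{n,S}|R_n(S)-\tilde R_n(S)|)$,
uniformly in $x$. Hence, by truncation, rounding and an affine change of
scale, it suffices to prove all our theorems under the following assumption,
which is in force from now on.
\begin{enumerate}
\item[(H0)] All coordinates of $\xi$ and of $R_n(S)$ take values in one
finite subset of $[0,1]$.
\end{enumerate}

For $a\in[0,1]^d$ and $y\in\BR^d$ put
\begin{align*}
G_n(a,y)&=\sum_{S\ne\emptyset}\prod_{j\in S}a^j\prod_{j\notin S}(1-a^j)\,R_n(S)
+\prod_{j\in I}(1-a^j)\,y,\\
\Phi^i_n(a,y)&=\max_{b\in\{0,1\}}G^i_n((b,a^{-i}),y).
\end{align*}
For a profile $x$ let $\Pi_{m,n}=\prod_{m\le k<n}\prod_{j\in I}(1-x^j_k)$, and
let $\Pi^{-i}_{m,n}$ be the same product without the factors with $j=i$. The
payoff and the best reply payoff from date $m$ on are
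\[
J_m(x)=E\Big(\sum_{n\ge m}\Pi_{m,n}G_n(x_n,0)+\Pi_{m,\infty}\xi\,\Big|\FF_m\Big),
\qquad B^i_m(x)=\esssup_uJ^i_m(u,x^{-i}).
\]
Thus $0\le J_m\le B_m\le1$, and $x$ is an $\varepsilon$-equilibrium if
$E(B_0(x)-J_0(x))\le\varepsilon$. If two profiles agree from date $m$ on, on
an event in $\FF_m$, then they have the same $J_m$ and $B_m$ on that event.
The family defining $B^i_m$ is upward directed, so
\begin{equation}
\label{eq2.1}
J_n=G_n\big(x_n,E(J_{n+1}|\FF_n)\big),\qquad
B_n=\Phi_n\big(x_n,E(B_{n+1}|\FF_n)\big).
\end{equation}

\begin{definition}
Let $m\le N$ and let $y$ be a bounded $\FF_N$ measurable vector. A pair
$(Y,z)$ of adapted processes, with $z_n\in[0,1]^d$, is a solution of the
reflected system on $[m,N]$ with terminal condition $y$ (RS$(m,N,y)$ for
short) if $Y_N=y$ and
\[
Y_n=G_n\big(z_n,E(Y_{n+1}|\FF_n)\big)=\Phi_n\big(z_n,E(Y_{n+1}|\FF_n)\big),
\quad m\le n<N.
\]
\end{definition}

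In other words, $Y^i_n$ lies above the payoff that player $i$ gets by
stopping, and she stops with positive probability only when the two are
equal. For $d=1$ the system reads $Y_n=R_n(1)\vee E(Y_{n+1}|\FF_n)$.

\begin{lemma}
\label{lm2.1}
{\rm RS}$(m,N,y)$ has a solution. Every solution $(Y,z)$ has the following
properties.
\begin{enumerate}
\item[\rm(i)] If $x$ is a profile equal to $z$ on $[m,N)$, then
\begin{align*}
J_m(x)&=Y_m+E\big(\Pi_{m,N}(J_N(x)-y)\,|\FF_m\big),\\
B^i_m(x)&\le Y^i_m+E\big(\Pi^{-i}_{m,N}(B^i_N(x)-y^i)^+|\FF_m\big).
\end{align*}
\item[\rm(ii)] Let $m\le n<n'\le N$ and $\ell\in[0,1]$, and let $F$ be the
event that $R^i_k(i)=\ell$ for some $k\in[n,n')$. Then
$Y^i_n\ge\ell\,E(\mathbf 1_F\Pi^{-i}_{n,n'}|\FF_n)$, where the product is
computed from $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
The equality $G_n(a,y')=\Phi_n(a,y')$ says that $a$ is a mixed Nash
equilibrium of a finite game. The Nash correspondence has a closed graph and
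nonempty compact values, so it has a Borel selector. Backward induction now
gives a solution. Assertion (i) follows by backward induction from
(\ref{eq2.1}), because $G_n(a,\cdot)$ is affine with slope
$\prod_j(1-a^j)$ and
\[
\Phi^i_n(a,y')\le\Phi^i_n(a,y'')+\prod_{j\ne i}(1-a^j)\,(y'^i-y''^i)^+.
\]
By the same induction, $Y^i_n$ dominates the payoff of player $i$ against
$z^{-i}$ for any strategy that stops before $N$. Let her stop at the first
$k\in[n,n')$ with $R^i_k(i)=\ell$, and at $n'-1$ if there is none. Since all
payoffs are nonnegative, this gives (ii).
\end{proof}

Set
\[
\bar R^i_m=\sup_{n\ge m}R^i_n(i),\qquad L^i=\lim_{m\to\infty}\bar R^i_m .
\]
The vector $L$ will play the role of the barrier.

\begin{lemma}
\label{lm2.2}
Let $m\le\sigma\le\tau$ be bounded stopping times and let $x_n=0$ for
$\sigma\le n<\tau$. Then
\[
J_\sigma(x)=E(J_\tau(x)|\FF_\sigma),\qquad
B_\sigma(x)\le E(B_\tau(x)\vee\bar R_m|\FF_\sigma).
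\]
For the zero profile, $J_m(0)=E(\xi|\FF_m)$ and
$B_m(0)\le E(\xi\vee\bar R_m|\FF_m)$.
\end{lemma}
\begin{proof}
On $\{\sigma\le n<\tau\}$ we have $J_n=E(J_{n+1}|\FF_n)$ and
$B^i_n=R^i_n(i)\vee E(B^i_{n+1}|\FF_n)$. The martingale
$E(B^i_\tau\vee\bar R^i_m|\FF_n)$ dominates $R^i_n(i)$ for $n\ge m$, and it
dominates $B^i_\tau$ at time $\tau$. So the first assertion follows by
backward induction. Against the zero profile, the pathwise payoff of player
$i$ is an average of $\xi^i$ and of the $R^i_n(i)$, $n\ge m$. This gives the
second assertion.
\end{proof}

We shall localize on events $A\in\FF_\infty$, which the players learn only in
the limit. For uniformly bounded sequences of random vectors we write
$X_m\preceq X'_m$ on $A$ if $E(\mathbf 1_A(X_m-X'_m)^+)\to0$ as $m\to\infty$.
If $\sigma_m\ge m$ are stopping times, then
\begin{equation}
\label{eq2.2}
X_m\preceq X'_m\quad\Longrightarrow\quad
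E(X_m|\FF_{\sigma_m})\preceq E(X'_m|\FF_{\sigma_m}).
\end{equation}
Indeed,
$E(\mathbf 1_AE((X_m-X'_m)^+|\FF_{\sigma_m}))
=E(P(A|\FF_{\sigma_m})(X_m-X'_m)^+)$, and
$P(A|\FF_{\sigma_m})\to\mathbf 1_A$ in $L^2$.

\begin{definition}
The game is $\gamma$-solvable on $A\in\FF_\infty$ if there are profiles $x^m$
such that $B_m(x^m)\preceq J_m(x^m)+\gamma$ on $A$.
\end{definition}

\begin{lemma}
\label{lm2.3}
\begin{enumerate}
\item[\rm(i)] For every profile $x$ and $m\le N$ there is a profile $x'$ such
that $B_m(x')-J_m(x')\le E(B_N(x)-J_N(x)|\FF_m)$. In particular, it suffices
to check $\gamma$-solvability along a subsequence of dates.
\item[\rm(ii)] If $\Omega$ is a countable union of events on each of which the
game is $\gamma$-solvable, then the game has an $\varepsilon$-equilibrium for
every $\varepsilon>\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), replace $x$ on $[m,N)$ by the second component of a solution of
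RS$(m,N,J_N(x))$, and apply Lemma \ref{lm2.1}(i) and (\ref{eq2.2}). For (ii),
let $\delta>0$. Choose disjoint events $A_1,\dots,A_l$ of total probability at
least $1-\delta$ on which the game is $\gamma$-solvable. There are
$\FF_m$ measurable partitions $(A_{k,m})_{k\le l}$ of $\Omega$ with
$P(A_k\setminus A_{k,m})\to0$. From date $m$ on, use on $A_{k,m}$ the $m$th
profile attached to $A_k$. The resulting profiles satisfy
$\limsup_mE(B_m-J_m)\le\gamma+\delta$. Now apply (i) to the dates $0$ and $m$.
\end{proof}

\section{Games with $d$ players: the case of a diffuse filtration}
\label{sec3}

Fix $\kappa\in(0,1)$. We call $A\in\FF_\infty$ {\em homogeneous} if $\xi$ is
constant on $A$ and so is, for each $i$, the set of values that $R_n(i)$ takes
infinitely often. By (H0), $\Omega$ is a finite union of homogeneous events.
When such an event is fixed, $L$ denotes the constant value of the barrier on
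it, so that $\bar R_m\preceq L$. We then write $\RR_i$ for the set of values
$r$ taken infinitely often by $R_n(i)$ and such that $r^i=L^i$. This set is
nonempty. Put
\[
D(w)=\max_{i\in I}(L^i-w^i),\qquad w\in\BR^d .
\]

\begin{definition}
Let $w\in[0,1]^d$, $D(w)\le2\kappa$, $e\ge3\kappa$ and $s\ge0$. The triple
$(w,e,s)$ is attainable on a homogeneous event $A$ if there are profiles $x^m$
such that
\begin{equation}
\label{eq3.1}
B_m(x^m)\preceq w+e,\qquad J_m(x^m)\succeq w-s\qquad\mbox{on }A.
\end{equation}
\end{definition}

In this case the game is $(e+s)$-solvable on $A$. Attainability is preserved
if we increase $e$ or $s$, or shrink $A$. Since $L\le w+e$, Lemma \ref{lm2.2}
and (\ref{eq2.2}) show that waiting is harmless in the following sense.
\begin{enumerate}
\item[(W)] Let $m\le\sigma_m\le\tau_m$ be bounded stopping times and let the
$m$th profile vanish on $[\sigma_m,\tau_m)$. If the two bounds in
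(\ref{eq3.1}) hold at the dates $\tau_m$, then they hold at the dates
$\sigma_m$.
\end{enumerate}

We shall start from a triple with $s=1$ and decrease $s$ by three operations.
In the proofs, $x^m$ are the profiles from (\ref{eq3.1}), and we omit the
dependence of the auxiliary dates on $m$. The first operation is penalization.

\begin{lemma}
\label{lm3.1}
Let $(w,e,s)$ be attainable on $A$, with $D(w)\le\kappa$ and $w^i\le L^i$. Let
$r\in\RR_i$, $t\in[0,\kappa]$ and $\tilde w=(1-t)w+tr$. Then
$0\le D(\tilde w)\le2\kappa$, and $(\tilde w,e,(1-t)s)$ is attainable on $A$.
\end{lemma}
\begin{proof}
We have $w^i\le\tilde w^i\le L^i$ and $L^j-\tilde w^j\le\kappa+t$ for all $j$.
This proves the first claim.

Given $m$, choose $N>m$ so large that, on $A$ and outside an event of
probability $1/m$, we have $R_n(i)=r$ for some $n\in[m,N)$. Let $\tau$ be the
first such $n$, and $\tau=N-1$ if there is none. Consider the profile that
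vanishes on $[m,N)$, except that player $i$ stops with probability $t$ at
$\tau$, and that follows $x^N$ from $N$ on. By (W) and (\ref{eq2.2}),
\[
E(B_{\tau+1}|\FF_\tau)\preceq w+e,\qquad E(J_{\tau+1}|\FF_\tau)\succeq w-s.
\]
Hence $J_\tau\succeq\tilde w-(1-t)s$ by (\ref{eq2.1}). To estimate $B_\tau$ we
look at the two terms in the maximum defining $\Phi_\tau$. The term in which
the player stops is $\preceq L^j+\kappa\le\tilde w^j+e$ for every $j$. The
term in which she continues is $\preceq tr^j+(1-t)(w^j+e)\le\tilde w^j+e$ if
$j\ne i$, and it is $\preceq w^i+e\le\tilde w^i+e$ if $j=i$. Thus
$B_\tau\preceq\tilde w+e$. An application of (W) on $[m,\tau)$ completes the
proof.
\end{proof}

The second operation is a jump back towards the barrier. If no such jump is
available, then the reflected system itself ends the game with high
probability.

\begin{lemma}
\label{lm3.2}
Let $(w,e,s)$ be attainable on $A$ and let $\eta>0$. Then $A$ splits into
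finitely many events $A_0,A_1,\dots$ such that the game is
$(e+\kappa s)$-solvable on $A_0$, and on each of the other events a triple
$(w',e+\eta,s+\eta)$ with $D(w')\le\kappa$ is attainable.
\end{lemma}
\begin{proof}
Choose dates $m_1<m_2<\cdots$ such that $P(A\setminus F_j)\to0$, where $F_j$
is the event that for every $i$ there is $n\in[m_j,m_{j+1})$ with
$R^i_n(i)=L^i$. Fix $M$ with $(1-\kappa/2)^M\le\kappa$, and let $(Y^k,z^k)$ be
a solution of RS$(m_k,m_{k+M},w)$. By a pair we mean indices $(j,k)$ with
$k\le j<k+M$. Let $A_0$ be the part of $A$ on which $D(Y^k_{m_j})\le\kappa$
for only finitely many pairs. Take a finite $\eta$-net in the set
$\{y\in[0,1]^d:D(y)\le\kappa\}$. Then $A\setminus A_0$ splits into finitely
many events $A'$, to each of which there corresponds a point $w'$ of the net
such that, on $A'$,
\begin{equation}
\label{eq3.2}
|Y^k_{m_j}-w'|\le\eta
\end{equation}
for infinitely many pairs.

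We first consider one of the events $A'$. Given $m$, choose $l$ with
$m_l\ge m$ so large that, on $A'$ and outside an event of probability $1/m$,
(\ref{eq3.2}) holds for some pair with $m\le m_j\le m_l$. Let $(j,k)$ be the
lexicographically first such pair, and $(j,k)=(l,l)$ if there is none. Then
$\tau=m_j$ is a stopping time, and $k$ and $\sigma=m_{k+M}$ are $\FF_\tau$
measurable. Put $N=m_{l+M}$. Consider the profile that vanishes on
$[m,\tau)$, follows $z^k$ on $[\tau,\sigma)$, vanishes on $[\sigma,N)$ and
follows $x^N$ from $N$ on. By (W), $B_\sigma\preceq w+e$ and
$J_\sigma\succeq w-s$. Applying Lemma \ref{lm2.1}(i) for each value of
$(j,k)$, we get on $A'$
\begin{align*}
B_\tau&\le Y^k_\tau+E((B_\sigma-w)^+|\FF_\tau)\preceq w'+\eta+e,\\
J_\tau&\ge Y^k_\tau-E((w-J_\sigma)^+|\FF_\tau)\succeq w'-\eta-s.
\end{align*}
By (W), the triple $(w',e+\eta,s+\eta)$ is attainable on $A'$.

We now turn to $A_0$. Below, the products $\Pi$ are computed from $z^k$. By
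Lemma \ref{lm2.1}(ii), for every pair $(j,k)$,
\[
D(Y^k_{m_j})\le1-E(\Pi_{m_j,m_{j+1}}|\FF_{m_j})+P(F_j^c|\FF_{m_j}).
\]
Therefore $E(\Pi_{m_j,m_{j+1}}|\FF_{m_j})\le1-\kappa/2$ on the $\FF_{m_j}$
measurable event
\[
H_{j,k}=\{D(Y^k_{m_j})>\kappa,\ P(F_j^c|\FF_{m_j})\le\kappa/2\}.
\]
Let $H_k=\bigcap_{k\le j<k+M}H_{j,k}$. Successive conditioning gives
\[
E(\mathbf 1_{H_k}\Pi_{m_k,m_{k+M}}|\FF_{m_k})\le(1-\kappa/2)^M\le\kappa.
\]
By the definition of $A_0$ and (\ref{eq2.2}), $P(A_0\setminus H_k)\to0$. Hence
$E(\Pi_{m_k,m_{k+M}}|\FF_{m_k})\preceq\kappa$ on $A_0$ as $k\to\infty$.
Consider the profile that follows $z^k$ on $[m_k,m_{k+M})$ and $x^{m_{k+M}}$
afterwards. By Lemma \ref{lm2.1}(i),
\[
B_{m_k}\preceq Y^k_{m_k}+e,\qquad J_{m_k}\succeq Y^k_{m_k}-\kappa s
\qquad\mbox{on }A_0.
\]
By Lemma \ref{lm2.3}(i), the game is $(e+\kappa s)$-solvable on $A_0$.
\end{proof}

The third operation is a lottery, and it is the only one that needs
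randomness. We call $A\in\FF_\infty$ {\em diffuse} if for every
$\vartheta\in(0,1)$ there are events $C_m\in\FF_\infty$ such that
$P(C_m|\FF_m)\to\vartheta$ in probability on $A$.

\begin{lemma}
\label{lm3.3}
Let $A$ be homogeneous and diffuse. If $(w,e,s)$ and $(w',e,s)$ are attainable
on $A$, then so is $((1-\vartheta)w+\vartheta w',e,s)$ for every
$\vartheta\in[0,1]$.
\end{lemma}
\begin{proof}
We may assume that $0<\vartheta<1$. After changing $C_m$ on an event of
probability at most $1/m$, we may also assume that $C_m\in\FF_N$ for some
$N=N(m)\ge m$. Consider the profile that vanishes on $[m,N)$ and from $N$ on
follows the $N$th profile attached to $w'$ on $C_m$, and the one attached to
$w$ on $C_m^c$. Put $W_m=w\mathbf 1_{C_m^c}+w'\mathbf 1_{C_m}$. Since
$L\le W_m+e$, we have $B_N\vee\bar R_m\preceq W_m+e$ and $J_N\succeq W_m-s$.
Moreover, $E(W_m|\FF_m)\to(1-\vartheta)w+\vartheta w'$ in probability on $A$.
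The claim follows from Lemma \ref{lm2.2}, (\ref{eq2.2}) and the convexity of
$D$.
\end{proof}

\begin{proposition}
\label{pr3.4}
Every diffuse event is a finite union of events on which the game is
$6\kappa$-solvable.
\end{proposition}
\begin{proof}
We may assume that the event $A$ is homogeneous. If $\xi\ge L$ on $A$, then by
Lemma \ref{lm2.2} the zero profile shows that the game is $0$-solvable on $A$.
So suppose that $\xi^{i_0}<L^{i_0}$ for some $i_0$. Let $w_0$ have the
coordinate $L^{i_0}$ at $i_0$ and all other coordinates equal to $1$. Then
$D(w_0)=0$, and for the zero profile $B_m\preceq\xi\vee L\le w_0$ and
$J_m\ge0\ge w_0-1$. Thus $(w_0,3\kappa,1)$ is attainable on $A$.

Choose $K$ with $(1-\kappa)^K\le\kappa$ and put
\[
\eta=\kappa/K,\qquad e_k=3\kappa+k\eta,\qquad s_k=(1-\kappa)^k+k\eta .
\]
We claim that for every $k\le K$ the event $A$ splits into finitely many
events, on each of which either the game is $6\kappa$-solvable or a triple
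$(w,e_k,s_k)$ with $0\le D(w)\le\kappa$ is attainable. We have just proved
this for $k=0$.

Let $k<K$ and let such a triple be attainable on some event. Since
$D(w)\ge0$, there is $i$ with $w^i\le L^i$. Lemma \ref{lm3.1} with $t=\kappa$
gives an attainable triple $(\tilde w,e_k,(1-\kappa)s_k)$ with
$0\le D(\tilde w)\le2\kappa$. If $D(\tilde w)\le\kappa$, the induction step is
complete. Otherwise we apply Lemma \ref{lm3.2}. On $A_0$ the game is
$6\kappa$-solvable, because $e_k\le4\kappa$ and $s_k\le2$. On each of the
other events both $(\tilde w,e_{k+1},s_{k+1})$ and a triple
$(w',e_{k+1},s_{k+1})$ with $D(w')\le\kappa$ are attainable. By continuity,
the segment joining $\tilde w$ and $w'$ contains a point $w''$ with
$D(w'')=\kappa$. By Lemma \ref{lm3.3}, $(w'',e_{k+1},s_{k+1})$ is attainable.
This proves the claim. Since $e_K+s_K\le6\kappa$, the proposition follows.
\end{proof}

\begin{theorem}
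\label{th3.5}
Assume {\rm(H1)} and {\rm(H2)}. Then, for any number of players and every
$\varepsilon>0$, the game has an $\varepsilon$-equilibrium.
\end{theorem}
\begin{proof}
Let $U_m$ be a random variable given by (H2), and let $q_m$ be its conditional
$\vartheta$-quantile given $\FF_m$. Then $P(U_m\le q_m|\FF_m)=\vartheta$, so
$\Omega$ is diffuse. Apply Proposition \ref{pr3.4} with
$6\kappa<\varepsilon$ and Lemma \ref{lm2.3}(ii).
\end{proof}

\begin{corollary}
Assume {\rm(H1)}. Let $\beta_0,\beta_1,\dots$ be independent fair
$\{0,1\}$-valued coins, independent of $\FF_\infty$. Then, for any number of
players and every $\varepsilon>0$, the game played with the filtration
$\FF_n\vee\sigma(\beta_0,\dots,\beta_n)$ has an $\varepsilon$-equilibrium.
\end{corollary}
\begin{proof}
The enlarged filtration satisfies (H2) with $U_m=\sum_{n>m}2^{-n}\beta_n$.
\end{proof}

\section{Games with $d$ players: the case of a general filtration}
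\label{sec4}

We call a game deterministic if $\Omega$ consists of one point. The next
theorem shows that such games are the only possible obstruction.

\begin{theorem}
\label{th4.1}
Fix $d$, and assume that every deterministic $d$-player game satisfying
{\rm(H0)} has an $\varepsilon$-equilibrium for every $\varepsilon>0$. Then the
same is true of every $d$-player game satisfying {\rm(H1)}, on any filtered
probability space.
\end{theorem}
\begin{proof}
Under (H0) the data $\zeta=(R,\xi)$ form a random element of a countable
product of finite sets. We identify this space with $[0,1]$ by a Borel
isomorphism. Consider all events of the form $\{\zeta=\zeta'\}$, where
$\zeta'$ is $[0,1]$-valued and $\FF_k$ measurable for some finite $k$. Let
$A^*$ be their essential supremum. It is the union of countably many of them.

Let $\vartheta\in(0,1)$ and let $q_m$ be the smallest conditional
$\vartheta$-quantile of $\zeta$ given $\FF_m$. Since
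$\{\zeta=q_m\}\subset A^*$ a.s.,
\[
\vartheta\le P(\zeta\le q_m|\FF_m)\le\vartheta+P(A^*|\FF_m).
\]
Hence $\Omega\setminus A^*$ is diffuse, and Proposition \ref{pr3.4} applies to
it. By Lemma \ref{lm2.3}(ii), it remains to show that for every $\gamma>0$ the
game is $\gamma$-solvable on each event $\{\zeta=\zeta'\}$ as above.

Fix $m\ge k$. Consider the set of pairs consisting of deterministic data and a
deterministic profile for which $B_m\le J_m+\gamma$. This set is Borel,
because in a deterministic game $B^i_m$ is a supremum over the countably many
stopping dates, including $\infty$. Its sections are nonempty by the
assumption, applied to the game that starts at date $m$. By the Jankov--von
Neumann theorem \cite[Theorem 18.1]{Kechris}, a Borel set with nonempty
sections in a product of Polish spaces has a universally measurable selector.
Composing it with $\zeta'$ and changing the result on a null set, we obtain a
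profile $x^m$ on $[m,\infty)$ which is $\FF_k$ measurable and is a.s.\ a
$\gamma$-equilibrium, from date $m$ on, of the deterministic game
$\zeta'(\omega)$. Along each path, any strategy is a deterministic strategy.
The pathwise payoffs for the data $\zeta$ and $\zeta'$ agree on
$\{\zeta=\zeta'\}$ and differ by at most $1$ elsewhere. Therefore
\[
B_m(x^m)-J_m(x^m)\le\gamma+2P(\zeta\ne\zeta'|\FF_m)\preceq\gamma
\qquad\mbox{on }\{\zeta=\zeta'\}.\qedhere
\]
\end{proof}

\section{Games with three players}
\label{sec5}

Until Theorem \ref{th5.4} the game is deterministic and $d\le3$. We use the
notation of Section \ref{sec3} with $A=\Omega$. Fix $n_0$ such that each value
of $R_n(i)$ with $n\ge n_0$ is taken infinitely often. Then $\bar R_m=L$ for
$m\ge n_0$. Define the punishment levels and the set of players who can be
held down to the barrier by
\[
v^i_m=\inf_xB^i_m(x),\qquad v^i=\liminf_{m\to\infty}v^i_m,\qquad
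I_0=\{i:v^i\le L^i\}.
\]
By Lemma \ref{lm2.2}, $v^i_m\le v^i_N\vee L^i$ for $n_0\le m\le N$. Hence
\begin{equation}
\label{eq5.1}
v^i_m\le v^i\vee L^i,\qquad m\ge n_0.
\end{equation}

\begin{lemma}
\label{lm5.1}
If $j\notin I_0$, then $\xi^j>L^j$, and $r^j>L^j$ for all $r\in\RR_i$ with
$i\ne j$.
\end{lemma}
\begin{proof}
The zero profile gives $v^j\le\xi^j\vee L^j$. If player $i$ stops with
probability $\delta$ whenever $R_n(i)=r$, and nobody stops otherwise, then
$B^j_m\le r^j\vee(L^j+\delta)$ for $m\ge n_0$. So $v^j\le r^j\vee L^j$. Both
claims follow, since $v^j>L^j$.
\end{proof}

If $I_0=\emptyset$, then $\xi\ge L$ and the game is $0$-solvable. Assume that
$I_0\ne\emptyset$. By the minimax theorem, one of the following conditions
holds.
\begin{enumerate}
\item[(A1)] There are $\beta_i\ge0$ and $\bar r_i\in\mathrm{conv}\,\RR_i$,
$i\in I_0$, such that $\sum_{i\in I_0}\beta_i(\bar r_i^j-L^j)>0$ for all
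$j\in I_0$.
\item[(A2)] There is a probability vector $\alpha$ on $I_0$ such that
$\sum_{j\in I_0}\alpha^j(r^j-L^j)\le0$ for all
$r\in\bigcup_{i\in I_0}\RR_i$.
\end{enumerate}
Under (A1) penalization alone will suffice. Under (A2) we shall use the
reflected system alone.

\begin{proposition}
\label{pr5.2}
Under {\rm(A1)} the game has an $\varepsilon$-equilibrium for every
$\varepsilon>0$.
\end{proposition}
\begin{proof}
Fix $\kappa\in(0,1)$. We first prove the following statement.
\begin{enumerate}
\item[$(*)$] Let $(w,3\kappa,s)$ be attainable, $w\ge L$ and $w^i=L^i$. If
$\bar r\in\mathrm{conv}\,\RR_i$, $t\in[0,1)$ and $w'=(1-t)w+t\bar r\ge L$,
then $(w',3\kappa,(1-t)s)$ is attainable.
\end{enumerate}
By subdividing the segment from $w$ to $w'$ we may assume that $t\le\kappa$.
Write $\bar r=\sum_{l=1}^k\mu_lr_l$ as a convex combination of points of
$\RR_i$, and put
\[
c_l=1-t+t\sum_{q\le l}\mu_q,\qquad
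w_l=c_l^{-1}\Big((1-t)w+t\sum_{q\le l}\mu_qr_q\Big),\qquad 0\le l\le k.
\]
Then $w_0=w$, $w_k=w'$, $w_l^i=L^i$ and $D(w_l)\le t$. Moreover,
$w_l=(1-t_l)w_{l-1}+t_lr_l$ with $t_l=1-c_{l-1}/c_l\le t$, and
$\prod_l(1-t_l)=1-t$. So $(*)$ follows from Lemma \ref{lm3.1}.

For $i\in I_0$, let $w_{[i]}$ have the coordinate $L^i$ at $i$ and all other
coordinates equal to $1$. By (\ref{eq5.1}), $(w_{[i]},3\kappa,1)$ is
attainable. Put $u_i=\bar r_i-L$. If $u_i\ge0$ for some $i\in I_0$, then
$(*)$ with $t=1-\kappa$ shows that the game is $4\kappa$-solvable.

Suppose now that every $u_i$, $i\in I_0$, has a negative coordinate. By Lemma
\ref{lm5.1} its index belongs to $I_0$, and $u_i^i=0$. So each $u_i$ has at
most $|I_0|-2$ positive coordinates with index in $I_0$. On the other hand, by
(A1), for each $j\in I_0$ there is $i\in I_0$ with $u_i^j>0$. Hence $|I_0|=3$,
and the positions of the positive coordinates define a permutation without
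fixed points. After relabelling the players, with indices modulo $3$,
\[
u_i^i=0,\qquad u_i^{i+1}=a_i>0,\qquad u_i^{i-1}=-b_i<0.
\]
Condition (A1) now reads $\beta_ia_i>\beta_{i+2}b_{i+2}$ for all $i$. Therefore
$a_1a_2a_3>b_1b_2b_3$.

Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis. Since
$a_2>0$, we have $L^3<1$. Move from $w_{[1]}$ towards $\bar r_1$ until the
third coordinate equals $L^3$. By $(*)$, this gives an attainable triple
$(L+h\mathbf e_2,3\kappa,s)$ with $h>0$ and $s\le1$. From any point
$L+h\mathbf e_{i-1}$ with $h>0$, statement $(*)$ with $\bar r=\bar r_i$ and
$t=h/(h+b_i)$ leads to the point $L+h'\mathbf e_{i+1}$, where
\[
\frac1{h'}=\frac1{a_i}+\frac{b_i}{a_i}\cdot\frac1h .
\]
Three consecutive steps use each player once, and so act on $1/h$ as an affine
map with slope $b_1b_2b_3/(a_1a_2a_3)<1$. Thus $1/h$ stays bounded along the
iteration, and $t$ stays bounded away from zero. After finitely many steps
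$s\le\kappa$, and the game is again $4\kappa$-solvable. Lemma \ref{lm2.3}(ii)
completes the proof.
\end{proof}

\begin{proposition}
\label{pr5.3}
Under {\rm(A2)} the game has an $\varepsilon$-equilibrium for every
$\varepsilon>0$.
\end{proposition}
\begin{proof}
Choose $p_0\in(0,1/2)$ so small that $v^j>L^j+3p_0$ for $j\notin I_0$, and
that, for all $i$ and $n\ge n_0$, the inequality $R^i_n(i)\ge L^i-3p_0$
implies $R^i_n(i)=L^i$. Let $0<\lambda<p_0^2$. Choose dates
$n_0\le m_1<m_2<\cdots$ such that $v_m\ge v-\lambda$ for $m\ge m_1$, and such
that each interval $[m_k,m_{k+1})$ contains, for every $i$, a date with
$R^i_n(i)=L^i$. Put
\[
\psi^i(w)=w^i-\lambda,\quad i\in I_0,\qquad\quad
\psi^j(w)=w^j\vee v^j,\quad j\notin I_0 .
\]

{\em Step 1.} Let $m=m_k<N=m_l$. We show that there are $w\in[0,1]^d$ and a
solution $(Y,z)$ of RS$(m,N,\psi(w))$ with $Y_m=w$. To a family
$(Y_n,z_n)_{m\le n<N}$ of points of $[0,1]^d\times[0,1]^d$, completed by
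$Y_N=\psi(Y_m)$, assign the set of all families $(Y'_n,z'_n)$ such that
$Y'_n=\Phi_n(z_n,Y_{n+1})$ and $z'^i_n$ maximizes
$G^i_n((\cdot,z_n^{-i}),Y_{n+1})$ over $[0,1]$. Note that $Y'_n\in[0,1]^d$,
because stopping yields a nonnegative payoff. This correspondence has a closed
graph and nonempty convex values. A fixed point, given by Kakutani's theorem,
is the required solution.

Let $j\notin I_0$ and $\delta>0$. By (\ref{eq5.1}), $z$ can be continued from
$N$ on by a profile with $B^j_N\le\psi^j(w)+\delta$. Lemma \ref{lm2.1}(i) then
gives $v^j_m\le w^j+\delta$. Together with Lemma \ref{lm2.1}(ii), this shows
that
\begin{equation}
\label{eq5.2}
w^j\ge v^j-\lambda\ \ (j\notin I_0),\qquad |\psi(w)-w|\le\lambda,\qquad
w^i\ge L^i\,\Pi^{-i}_{m,N}\ \ (i\in I).
\end{equation}

{\em Step 2.} We show that $p=1-\Pi_{m,N}\ge\sqrt\lambda/3$. We may assume
that $p\le p_0$. For $n\in[m,N)$ we have $|Y_n-w|\le p$, and the probability
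that somebody stops at $n$ is at most $p$. If $z^i_n>0$, then $Y^i_n$ is the
payoff of player $i$ from stopping, so $Y^i_n\le R^i_n(i)+p$. Consequently,
\[
L^i\ge R^i_n(i)\ge w^i-2p .
\]
By (\ref{eq5.2}) and the choice of $p_0$, this is impossible for
$i\notin I_0$, and for $i\in I_0$ it forces $R_n(i)\in\RR_i$. The probability
that the game ends in $[m,N)$ with at least two players stopping is at most
\[
\sum_{m\le n<N}\Pi_{m,n}\sum_{i<j}z^i_nz^j_n
\le3p\sum_{m\le n<N}(\Pi_{m,n}-\Pi_{m,n+1})=3p^2 .
\]
Put $h=\sum_{j\in I_0}\alpha^j(w^j-L^j)$. By (\ref{eq5.2}), $h\ge-p$. The
vector $w$ is the payoff of $z$ with the terminal value $\psi(w)$, so (A2)
yields
\[
h\le(1-p)(h-\lambda)+3p^2 .
\]
Hence $(1-p)\lambda\le3p^2-ph\le4p^2$, and the claim follows because
$p\le1/2$.

{\em Step 3.} For each pair $k<l$ fix a solution as in Step 1. Split
$[0,1]^d$ into finitely many sets of diameter at most $\lambda$, and colour
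the pair by the set that contains its vector $w$. By Ramsey's theorem, there
is an infinite set of indices all of whose pairs have the same colour. Put
$K=\lceil\lambda^{-3/4}\rceil$. We obtain dates $t_0<\dots<t_K$ and solutions
on the intervals $[t_q,t_{q+1}]$ whose initial values $w_0,\dots,w_{K-1}$ lie
within $\lambda$ of each other. Set $w_K=w_{K-1}$, so that
$|\psi(w_q)-w_{q+1}|\le2\lambda$ for $q<K$. Let $x$ follow these solutions on
$[t_0,t_K)$. Whatever $x$ does afterwards, $K$ applications of Lemma
\ref{lm2.1}(i) give
\begin{equation}
\label{eq5.3}
\begin{split}
J_{t_0}(x)&\ge w_0-2K\lambda-\Pi_{t_0,t_K},\\
B^i_{t_0}(x)&\le w^i_0+2K\lambda+\Pi^{-i}_{t_0,t_K}(B^i_{t_K}(x)-w^i_K)^+ .
\end{split}
\end{equation}

Put $\delta=\exp(-K\sqrt\lambda/6)$. By Step 2, $\Pi_{t_0,t_K}\le\delta^2$.
Since $\Pi^{-i}\Pi^{-j}\le\Pi$ for $i\ne j$, there is at most one player $i$
with $\Pi^{-i}_{t_0,t_K}>\delta$. If there is none, we continue $x$
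arbitrarily. If there is one, then
$\Pi^{-i}_{t_q,t_{q+1}}\ge\delta^{1/K}\ge1-\sqrt\lambda/6$ for some $q$. By
(\ref{eq5.2}) this implies $w^i_K\ge v^i\vee L^i-2\sqrt\lambda$. In view of
(\ref{eq5.1}), we can then continue $x$ from $t_K$ on so that
$B^i_{t_K}(x)\le w^i_K+3\sqrt\lambda$. In both cases (\ref{eq5.3}) gives
\[
B_{t_0}(x)-J_{t_0}(x)\le4K\lambda+\delta^2+\delta+3\sqrt\lambda .
\]
The right-hand side tends to zero as $\lambda\to0$. It remains to apply Lemma
\ref{lm2.3}(i) to the dates $0$ and $t_0$.
\end{proof}

\begin{theorem}
\label{th5.4}
Let $d\le3$ and assume {\rm(H1)}. Then, on any filtered probability space and
for every $\varepsilon>0$, the game has an $\varepsilon$-equilibrium.
\end{theorem}
\begin{proof}
For deterministic games satisfying (H0) this follows from Lemma
\ref{lm2.3}(ii) if $I_0=\emptyset$, and from Propositions \ref{pr5.2} and
\ref{pr5.3} otherwise. The general case follows from Theorem \ref{th4.1}.
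\end{proof}

\begin{remark}
The restriction $d\le3$ is essential only in Proposition \ref{pr5.2}, where it
forces the cyclic pattern of signs. The proof of Proposition \ref{pr5.3} works
for every $d$ if the bound $3p^2$ is replaced by $d^2p^2$ and the constants
are adjusted. For $d\ge4$ our argument therefore leaves open only
deterministic games that satisfy (A1).
\end{remark}

\end{document}
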